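\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newenvironment{demo}{\noindent{\it Proof.}}{\hfill$\blacksquare$\par\medskip}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
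\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title{Rigidity, Overconvergence and Torsion Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group. We show that an irreducible
rigid $G$-connection with regular singularities on an open subset of
$\P^1$ is overconvergent and has a Frobenius structure at $p$ under
three conditions: the singular points remain distinct modulo $p$, the
exponents are rational with denominators prime to $p$, and $p$ is not
a torsion prime of $G$ (theorem \ref{thm:main}). Nothing is assumed
about the $p$-adic size of the connection. The third condition is
empty for $\GL_n$, $\SL_n$ and the symplectic groups, and it holds for
every $p\ge7$ if the derived group of $G$ is simply connected. It
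cannot be omitted (theorem \ref{thm:sharp}).

Crew \cite[thm.~3]{crew} obtained a Frobenius structure for $G=\GL_n$
on the assumption that the equation is overconvergent. Later work
replaces this by an integrality assumption. Vargas-Montoya \cite{vm}
treats rigid operators over $\bQ$ whose coefficients have Gauss norm
at most $1$. Esnault and Groechenig treat rigid connections in any
dimension, for all sufficiently large $p$ in \cite{eg1}, and in
\cite{eg2} for odd $p$ when the connection has a model over the Witt
vectors. For $\GL_n$ one expects from Katz's construction by middle
convolution \cite{katz} that no such assumption is needed. That
construction is not available for other groups, since a rigid
$G$-connection need not be rigid in any faithful representation.
F{\ae}rgeman \cite{faer} proves that these connections are motivic,
but this does not identify the primes of good reduction. Particular
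families of irregular $G$-connections are treated in \cite{xz,xy}.

The main problem is thus to bound the connection $p$-adically. For
linear groups, and symplectic groups when $p=2$, we shift the
exponents by integers until they are small, and show that the residue
matrices become small with them (proposition \ref{prop:linear}). In
general we argue by contradiction. A connection that is too large
degenerates modulo $p$ to a Higgs field that is not nilpotent. Its
logarithmic lattices form a compact cycle in a moduli space, and by
rigidity this cycle has a nonzero intersection number with one of its
components. In characteristic $p$, however, scaling the Higgs field
moves the cycle off itself (theorem \ref{thm:good}). The group $G_2$
at $p=3$ needs a separate computation. Once the bound is known,
Frobenius permutes a finite set of connections; this last idea is
taken from \cite{eg1,eg2}.

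Theorem \ref{thm:sharp} shows that our set of primes is exactly the
right one for all groups of type $A_n$, $C_n$, $B_3$, $D_4$ and $G_2$.
For the other types we do not know whether the conclusion fails at
every torsion prime.

\section{Rigidity and Radius of Convergence}

Let $K$ be a finite extension of $\bQ_p$, with ring of integers $\V$
and residue field $k$. We enlarge $K$ whenever convenient, and take
isomorphism classes over $\bar K$. We fix an isomorphism
$\bar K\simeq\mathbb{C}$ in order to speak of monodromy. Let
$S\subset\P^1(K)$ be finite and nonempty, and put $U=\P^1\setminus S$.
Let $G$ be split connected reductive, with Lie algebra $\fg$, and let
$\fz$ be the center of $\fg$.

A \emph{$G$-connection} $E$ will mean a $G$-torsor on $U$ with a
regular singular connection. Each representation $V$ of $G$ gives a
module with connection $E(V)$. The monodromy of $E$ is a tuple
$(g_s)_{s\in S}$ in $G$ with product $1$, and we write $C_s$ for the
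conjugacy class of $g_s$. We call $E$ \emph{irreducible} if the $g_s$
lie in no common proper parabolic subgroup, and \emph{rigid} if
$H^1(\P^1,j_*E(\fg))=0$, where $j:U\to\P^1$ is the inclusion.

An irreducible tuple has a closed orbit, and its centralizer has Lie
algebra $\fz$ \cite{rich}. By the Euler characteristic formula, an
irreducible $E$ is therefore rigid if and only if
\begin{equation}\label{eq:rigid}
  \sum_{s\in S}\dim C_s=2\dim\fg-2\dim\fz .
\end{equation}
The group $H^1(\P^1,j_*E(\fg))$ classifies first order deformations
with fixed local classes. So if $E$ is irreducible and rigid, the
orbit of $(g_s)$ is open and closed in
\begin{equation}\label{eq:betti}
  \Big\{(h_s)\in\prod_s\overline{C_s}\ :\ \prod_s h_s=1\Big\}.
\end{equation}
In particular there are only finitely many irreducible rigid
$G$-connections with given local classes.

We will use the following conditions.
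\begin{description}
\item[H1] The points of $S$ have distinct reductions in $\P^1(k)$.
\item[H2] There is an integer $N$ prime to $p$ such that every $g_s^N$
  is unipotent. Equivalently, the exponents of all $E(V)$ lie in
  $\bZ_{(p)}$.
\item[H3] $p$ is not a torsion prime of $G$.
\end{description}
The torsion primes \cite{steinberg} are the primes dividing the order
of $\pi_1(G_{der})$, together with those of the simple factors of the
root system. The latter are $2$ for $B_n$ ($n\ge3$), $D_n$ ($n\ge4$)
and $G_2$; $2,3$ for $F_4$, $E_6$, $E_7$; and $2,3,5$ for $E_8$.

Let $F$ be the completion of $K(x)$ for the Gauss norm, and put
$\partial=d/dx$ and $\omega=|p|^{1/(p-1)}$. The \emph{generic radius}
of a module with connection $M$ is
$R(M)=\omega/|\partial|_{sp}\le1$, where $|\partial|_{sp}$ is the
spectral norm on $M\otimes F$. We refer to \cite[ch.~6, 9--11]{ked}
for its properties. A lower bound on $R$ is inherited by sums, tensor
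products, duals and subquotients, and $R$ is unchanged by extension of
$K$. We may thus define $R(E)=R(E(V))$ for any faithful $V$. The
module $M$ defines an overconvergent isocrystal $M^\dagger$ on the
reduction of $U$ exactly when $R(M)=1$.

Two consequences of the definition will be used repeatedly. If
$\partial$ preserves a lattice in $M\otimes F$, then $R(M)\ge\omega$.
If $0<|\hbar|<1$ and $\hbar\partial$ preserves a lattice, it induces a
\emph{linear} endomorphism $\theta$ of the reduction, and
\begin{equation}\label{eq:nilp}
  \theta\text{ is nilpotent}\iff|\hbar\partial|_{sp}<1.
\end{equation}

\begin{lemma}\label{lem:lift}
  Let $Z$ be the connected center of $G$, and let $G_1,\dots,G_r$ be
  the simple factors of the simply connected cover of $G_{der}$. Under
  {\rm\bf H2} and {\rm\bf H3}, an irreducible rigid $G$-connection is
  induced from a $Z\times\prod G_i$-connection whose components are
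  irreducible, rigid, and satisfy {\rm\bf H2}.
\end{lemma}
\begin{demo}
  Lift each $g_s$ to an element whose semisimple part has order prime
  to $p$. The product of the lifts lies in the kernel of the isogeny,
  and its component in $Z$ has order prime to $p$. Its $p$-primary
  part therefore lies in the kernel of $\prod G_i\to G_{der}$, and is
  trivial by \textbf{H3}. Dividing one of the lifts by this product
  gives the required tuple. Irreducibility and rigidity depend only on
  the image in the adjoint group, and pass to its factors.
\end{demo}

\section{Linear and Symplectic Groups}

In this section $G$ is $\GL_n$ or $\Sp_n\subset\GL_n$, and $\fg$ is
identified with its dual by the trace form. We consider tuples
$A=(A_s)\in\fg^S$ with $\sum A_s=0$ that have the following property:
\begin{equation}\label{eq:additive}
  \text{if }\sum_s[\varphi_s,A_s]=0,\text{ there is a }\varphi\in\fg
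  \text{ with }[\varphi_s,A_s]=[\varphi,A_s]\text{ for all }s.
\end{equation}

\begin{lemma}\label{lem:small}
  There is a constant $c$, depending only on $G$, $|S|$ and $p$, such
  that any such tuple over $\bar K$ whose eigenvalues have absolute
  value at most $\epsilon$ is conjugate under $\GL_n(\bar K)$ to a
  tuple of matrices of norm at most $c\epsilon$.
\end{lemma}
\begin{demo}
  For $f,h$ in the graded ring $\bQ[\fg^S]^G$ put
  $\{h,f\}=\sum_s\tr(A_s[d_sh,d_sf])$, where $d_s$ is the partial
  differential. Let $I$ be the homogeneous ideal generated by these
  brackets and by the invariants vanishing on $\sum A_s=0$. Every
  invariant $f$ satisfies $\sum[d_sf,A_s]=0$. Applying
  (\ref{eq:additive}) to $\varphi_s=d_sh$, we see that $I$ vanishes on
  the tuples in question.

  We claim that the origin of $\fg^S/\!/G$ is the only zero of $I$ at
  which all $A_s$ are nilpotent. Represent such a zero by a tuple $A$
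  with closed orbit and sum zero. Its stabilizer $H$ is reductive. By
  the Jacobson--Morozov theorem there are $h_s$ with $[h_s,A_s]=A_s$,
  and after projecting to $H$-invariants we may assume $h_s\in\fg^H$.
  Since $\sum[h_s,A_s]=0$, the tuple $(h_s)$ is an $H$-invariant
  conormal vector to the orbit. It thus defines an element of
  $(J/J^2)^G$, where $J$ is the ideal of the orbit. This lifts to an
  invariant $h$ with $d_sh=h_s$ at $A$. If $f$ is a homogeneous
  invariant of degree $m>0$, Euler's formula gives
  \[
    0=\{h,f\}(A)=-\sum_s\tr(A_s\,d_sf)=-mf(A),
  \]
  which proves the claim.

  It follows that $\bQ[\fg^S]^G/I$ is finite over the subring
  generated by the coefficients of the characteristic polynomials of
  the $A_s$. A homogeneous equation of integral dependence gives
  $|f(A)|\le(c_f\epsilon)^{\deg f}$ for each homogeneous invariant
  $f$. So there is a $c$ such that, for $|b|\ge c\epsilon$, all words
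  of length at most $2n$ in the $A_s/b$ have integral characteristic
  polynomials. Shirshov's theorem \cite[\S4.2]{rowen} says that a
  finitely generated algebra with a monic polynomial identity of
  degree $2n$ is a finite module as soon as these words are integral.
  Hence the $A_s/b$ preserve a lattice.
\end{demo}

\begin{prop}\label{prop:linear}
  Suppose that $G=\GL_n$, or that $G=\Sp_n$ and $p=2$. If $E$ is
  irreducible, rigid and satisfies {\rm\bf H2}, then $R(E)=1$.
\end{prop}
\begin{demo}
  Let $M$ be the module attached to the standard representation. In
  the symplectic case $M$ has no isotropic submodule, so it is an
  orthogonal sum of irreducible symplectic modules, each rigid for its
  own symplectic group. We may thus assume $M$ irreducible. After a
  change of coordinate in $\mathrm{PGL}_2(\V)$ we may also assume
  $S\subset\V$. Fix $\epsilon>0$.

  We first extend $E$ to a bundle $\E$ of degree zero on $\P^1$ with a
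  logarithmic connection, such that each residue $A_s$ has eigenvalues
  of absolute value at most $\epsilon$ and an adjoint orbit of
  dimension $\dim C_s$.

  In the symplectic case the exponents have odd order modulo $\bZ$. We
  can therefore choose a set of small representatives stable under
  $\lambda\mapsto-\lambda$. The corresponding Deligne extension is
  symplectic. As $\ad A_s$ has no nonzero integer eigenvalue, $A_s$ and
  $g_s$ have centralizers of the same dimension.

  In the linear case write the formal connection at $s$ as a sum of
  pieces $(V_a,d+(a+e)dt/t)$, with $e$ nilpotent and the $a$ distinct
  modulo $\bZ$. Grade $V_a=\bigoplus_{i\ge1}V_{a,i}$ so that
  $eV_{a,i}\subset V_{a,i-1}$ and $m_{s,a,i}=\dim V_{a,i}$ is the
  number of Jordan blocks of size at least $i$. Choose
  $\lambda_{s,a,i}\in a+\bZ$ strictly increasing in $i$. The lattice
  spanned by the $t^{\lambda_{s,a,i}-a}V_{a,i}$ is logarithmic. Its
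  residue is semisimple, with eigenvalues $\lambda_{s,a,i}$ of
  multiplicity $m_{s,a,i}$, so the centralizers of $A_s$ and $g_s$ both
  have dimension $\sum_{a,i}m_{s,a,i}^2$. By (\ref{eq:rigid}) the sum
  of all the $m_{s,a,i}^2$ is $(|S|-2)n^2+2$, so the $m_{s,a,i}$ have
  no common factor. The degree zero condition
  $\sum m_{s,a,i}\lambda_{s,a,i}=0$ therefore has solutions with
  $\lambda_{s,a,i}\in a+\bZ$. They form a coset of the lattice
  $\Lambda$ of integer solutions inside $\Lambda\otimes\bZ_{(p)}$, so
  there are arbitrarily small ones. To make a small solution
  increasing in $i$, add to it a large power of $p$ times the element
  of $\Lambda$ with entries $ni-\sum_{a',i'}i'm_{s,a',i'}$.

  Now consider the complex
  \[
    \ad\E\xrightarrow{\ \nabla\ }\mathcal{C}^1=
    \{\sigma\in\ad\E\otimes\Omega^1(S):
    \mathrm{Res}_s\,\sigma\in[\fg,A_s]\text{ for all }s\}.
  \]
  Its $H^0$ is $\fz$, and by Serre duality its $H^2$ is dual to $\fz$.
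  Its Euler characteristic is $2\dim\fg-\sum\dim C_s=2\dim\fz$. Hence
  $H^1=0$, and every global section of $\mathcal{C}^1$ is
  $[\nabla,\varphi]$ for a global section $\varphi$ of $\ad\E$.

  This forces $\E$ to be trivial. Otherwise it has summands $\O(a)$
  and $\O(-b)$ with $a,b>0$, which in the symplectic case we take to
  be dual. They give a section $\sigma$ of $\ad\E\otimes\Omega^1$ of
  rank one. Write $\sigma=[\nabla,\varphi]$. The eigenvalues of
  $\varphi$ are constant, and subtracting one of them gives a nonzero
  singular endomorphism $\psi$ with $\sigma=[\nabla,\psi]$. We argue
  as for rank one commutators of matrices \cite{laffey}. If $\sigma$
  kills the kernel of $\psi$, this kernel is stable under $\nabla$. If
  not, the image of $\sigma$ lies in that of $\psi$, and the latter is
  stable. Both cases contradict irreducibility.

  Thus $\nabla=d+\sum A_s\,dx/(x-s)$ with $\sum A_s=0$, and the
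  vanishing of $H^1$ gives (\ref{eq:additive}). By lemma
  \ref{lem:small}, $\partial$ acts in some basis as $\partial+A$ with
  $|A|\le c\epsilon$. If $c\epsilon\le1$, the operator
  $(\partial+A)^m$ has norm at most $\max(|m!|,c\epsilon)$. Letting
  $\epsilon\to0$ we get $|\partial|_{sp}\le|m!|^{1/m}$ for every $m$,
  so $|\partial|_{sp}\le\omega$.
\end{demo}

This proof does not use \textbf{H1}, and it works over any complete
field of mixed characteristic. So in \cite[thm.~3]{crew} the
overconvergence hypothesis follows from the others.

\section{Stable Reduction}\label{sec:stable}

In this section we assume \textbf{H1}. The group $G$ is adjoint,
simple and not of type $A$, and $p$ is good for $G$. This means that
$p\ge3$, that $p\ge5$ for the exceptional groups, and that $p\ge7$ for
$E_8$. We construct a smooth separated stack in which connections can
be specialized. The method is that of Langton \cite{langton}, in the
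spirit of \cite{ahlh}; see \cite{hz} for related results without
parabolic structure. We give proofs since we need all good primes.

Fix $T\subset B\subset G$ over $\V$. Let $\fb\supset\fn$ be the Lie
algebras of $B$ and its unipotent radical. Let $\alpha_i$ be the simple
roots, $\nu_i$ the fundamental coweights, $\rho=\sum\nu_i$, and $P_i$
the corresponding maximal parabolics. Let
$\kappa(\nu,\nu')=\sum_\alpha\alpha(\nu)\alpha(\nu')$ be the Killing
form and put $\chi_i=\kappa(\nu_i,\cdot)$. This is a positive multiple
of a fundamental weight. If $V_i$ is the Weyl module of highest weight
$\chi_i$, then $G/P_i$ is a closed subscheme of the space of lines in
$V_i$.

Fix $\hbar\in\V$ with $0<|\hbar|<1$, and
$\lambda_s\in X_*(T)\otimes\bZ_{(p)}$ for $s\in S$. Let $\M$ be the
stack over $\V$ of triples $\xi=(\E,D,(b_s))$, where:
\begin{itemize}
\item $\E$ is a $G$-torsor on $\P^1$;
\item $D$ is an $\hbar$-connection with logarithmic poles on $S$,
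  locally $\hbar d+A$;
\item $b_s$ is a reduction of $\E_s$ to $B$, with respect to which
  $\mathrm{Res}_sD\in\hbar\lambda_s+\fn$.
\end{itemize}
It is algebraic, and of finite type over the stack of $G$-torsors. On
the special fiber $\M_k$, $D$ is a Higgs field $\theta$ with residues
in $\fn$, and $\Gm$ acts by scaling $\theta$.

Choose strictly dominant $\gamma_s\in X_*(T)\otimes\bQ$ so small that
$|\langle\chi,\gamma_s\rangle|<1/2$ for all weights $\chi$ of the
$V_i$. We also require $\sum_s\langle w_s\chi_i,\gamma_s\rangle\notin\bZ$
for all $i$ and all $w_s$ in the Weyl group. Let $\xi$ be a geometric
point of $\M$, and $\sigma$ a reduction of $\E$ to a parabolic
$Q\supset B$. In a trivialization adapted to $b_s$, the point
$\sigma(s)$ lies in a cell $Bw_sQ/Q$. For a character $\chi$ of $Q$
put
\[
  \pdeg_\sigma(\chi)=\deg\chi(\sigma)+\sum_s\langle w_s\chi,\gamma_s\rangle .
\]
If $Q=P_i$ we write $\pdeg\sigma=\pdeg_\sigma(\chi_i)$, which is never
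zero. In this case $\sigma$ is a line subbundle $L\subset\E(V_i)$ in
the cone over $G/P_i$, and $\pdeg\sigma=\deg L+\sum\wt_s(L)$. Here
$\wt_s$ of a vector is the least value of
$\langle\chi,\gamma_s\rangle$ among the weights $\chi$ occurring in
it, in a trivialization adapted to $b_s$.

Let $\mu(\xi)$ be the maximum of
$\pdeg\sigma/\langle\chi_i,\rho\rangle$ over all $i$ and all
$D$-invariant reductions $\sigma$ to $P_i$, or $-\infty$ if there are
none. Let $\M^{\le c}$ be the locus $\mu\le c$. We call
$\M^{st}=\M^{\le0}$ the \emph{stable} locus.

\begin{lemma}\label{lem:open}
  $\M^{\le c}$ is open in $\M$ and of finite type over $\V$.
\end{lemma}
\begin{demo}
  In a family over a noetherian base, the nonzero maps
  $v:\O(m)\to\E(V_i)$ up to scalars form a projective scheme over the
  base. The conditions that $v$ lie in the cone, that $v\wedge Dv=0$,
  and that $\wt_s(v)\ge a_s$ or $v(s)=0$, are closed. Here $a_s$ runs
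  over the possible values of $\wt_s$. As these values differ by less
  than $1$, the saturation of $v$ has $\pdeg\ge m+\sum a_s$. Only
  finitely many $m$ with $m+\sum a_s>c\langle\chi_i,\rho\rangle$ occur
  in the family. Hence the locus $\mu>c$ is closed.

  A $G$-torsor on $\P^1$ over an algebraically closed field is induced
  from $\O(1)$ by a dominant coweight $\nu$. If
  $\alpha_i(\nu)>|S|-2$, its natural reduction to $P_i$ is
  $D$-invariant, because the bundle
  $(\fg/\Lie P_i)\otimes\Omega^1(S)$ has no sections. On $\M^{\le c}$
  this bounds $\langle\chi_i,\nu\rangle$, and hence $\alpha_i(\nu)$.
  So only finitely many $\nu$ occur.
\end{demo}

\begin{lemma}\label{lem:sep}
  Let $\xi_1,\xi_2$ be points of $\M$ over a complete discrete
  valuation ring with algebraically closed residue field, and let $g$
  be an isomorphism of their generic fibers. If $g$ does not extend,
  the special fibers have invariant reductions $\sigma_1,\sigma_2$ to
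  maximal parabolics with $\pdeg\sigma_1+\pdeg\sigma_2\ge0$.
\end{lemma}
\begin{demo}
  Let $\varpi$ be a uniformizer. By normality, $g$ fails to extend at
  the generic point of the special fiber of $\P^1$. By the Cartan
  decomposition, there are trivializations over the completed local
  ring of that point in which $g=\nu(\varpi)$, with $\nu\ne0$
  antidominant. Choose $i$ with $\alpha_i(\nu)<0$. The connection
  forms are integral and satisfy $A_2=\Ad(\nu(\varpi))A_1$. Modulo
  $\varpi$, $A_2$ therefore lies in $\Lie P_i$, and $A_1$ in the
  opposite parabolic subalgebra. This defines invariant reductions
  $\sigma_2$ and $\sigma_1$, with corresponding line subbundles
  $L_2\subset\E_2(V_i)$ and $L_1\subset\E_1(V_i^*)$ on the special
  fiber.

  The map $\varpi^{-\langle\chi_i,\nu\rangle}g:\E_1(V_i)\to\E_2(V_i)$
  is integral. Its reduction $u$ is generically the projection on the
  highest weight line, so it is a nonzero section of $L_1\otimes L_2$.
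  If $u(s)\ne0$ then $\wt_s(L_1)+\wt_s(L_2)\ge0$, because $g$ respects
  $b_s$. If $u(s)=0$, this sum is greater than $-1$, and $s$
  contributes at least $1$ to the degree of $L_1\otimes L_2$.
\end{demo}

Isomorphism schemes in $\M$ are affine. The valuative criterion
therefore shows that $\M^{st}$ has finite diagonal. It also shows that
if $\xi$ is a point over an algebraically closed field $K'$ with no
invariant parabolic reduction, then
$\xi:\mathrm{Spec}\,K'\to\M_{K'}$ is finite.

\begin{lemma}\label{lem:langton}
  Let $K'$ be a complete algebraically closed field with a nontrivial
  valuation of rank one, whose valuation ring $\V'$ is a $\V$-algebra.
  Let $\xi\in\M(\V')$, and suppose that $\xi_{K'}$ has no invariant
  parabolic reduction. Then $\xi_{K'}$ extends to a point of
  $\M^{st}(\V')$.
\end{lemma}
\begin{demo}
  Suppose the special fiber $\bar\xi$ has $\mu=\mu(\bar\xi)>0$,
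  attained by a reduction $\sigma$ to $P=P_i$. Trivialize $\E$ on an
  \'etale cover, compatibly with $\sigma$ on the special fiber. We can
  write $b_s=h_sw_s^{-1}B$, where $h_s\in G(\V')$ reduces into $P$.
  The transition functions, the $h_s$ and the connection forms lie in
  $P$ or $\Lie P$ modulo the maximal ideal, hence modulo some nonzero
  element $\varpi$ of it. Conjugating them by $\nu_i(t)$ gives, for
  $l$ large, a $\Gm$-equivariant point of $\M$ over the graded ring
  \[
    \mathcal{A}=\V'[t,u]/(t^lu-\varpi).
  \]
  It is equivariantly isomorphic to the constant family $\xi$ where
  $t$ is invertible. Let $\xi_0$ be its fiber at the closed point
  $t=u=0$. This is induced from the Levi quotient $L$ of $P$, and
  $\Gm$ acts on it through $\nu_i$. Setting $t=a$, with
  $|\varpi|<|a|^l<1$, gives a new model $\xi_a$ of $\xi_{K'}$ whose
  special fiber is $\xi_0$.

  We claim that $\mu(\xi_0)\le\mu$. Apply Borel's fixed point theorem
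  to the projective schemes in the proof of lemma \ref{lem:open}. It
  is then enough to bound $\pdeg\tau$ for an invariant reduction
  $\tau$ of $\xi_0$ to $P_j$ that is fixed by $\Gm$. Such a $\tau$
  takes values in a component $LwP_j/P_j$ of the fixed locus, where we
  may take $w\chi_j$ dominant for $L$. It thus amounts to an invariant
  reduction of the $L$-torsor to a standard parabolic of $L$. Its
  inverse image is an invariant reduction $\tau'$ of $\bar\xi$ to a
  standard parabolic $Q\subset P$, refining $\sigma$. We have
  $\pdeg\tau=\pdeg_{\tau'}(w\chi_j)$. For the local terms this is seen
  in a trivialization adapted to $\tau'$ in which $b_s$ is fixed by
  $T$. Write $w\chi_j=\sum a_m\chi_m$. Only indices with
  $Q\subset P_m$ occur, and $a_m\ge0$ for $m\ne i$. Moreover
  $\pdeg_{\tau'}(\chi_m)\le\mu\langle\chi_m,\rho\rangle$, with equality
  for $m=i$. Hence
  \[
    \pdeg\tau\le\mu\langle w\chi_j,\rho\rangle\le\mu\langle\chi_j,\rho\rangle,
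  \]
  as claimed.

  Consider the tensor product of $\det R\Gamma(\P^1,\ad\E)$ with the
  lines attached to the $b_s$ by the rational characters
  $\kappa(\gamma_s,\cdot)$. Let $\cL$ be a positive power of it that
  is a line bundle on $\M$. By Riemann--Roch, $\nu_i$ acts on the
  first factor at $\xi_0$ with weight $\deg\chi_i(\sigma)$. It acts on
  the others with weights $\langle w_s\chi_i,\gamma_s\rangle$. So its
  weight $m$ on $\cL(\xi_0)$ is a positive multiple of $\pdeg\sigma$,
  and $m>0$. The pullback of $\cL$ to $\mathcal{A}$ is a graded
  invertible module, hence free on a homogeneous generator. Comparing
  with the constant family gives
  \begin{equation}\label{eq:height}
    \cL(\xi_a)=a^{\pm m}\cL(\xi)\quad\text{inside }\cL(\xi_{K'}),
  \end{equation}
  where the sign depends only on conventions and not on $\xi$.

  Fix $c$ such that $\xi_{K'}$ has a model in $\M^{\le c}$, and fix a
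  nonzero vector $v\in\cL(\xi_{K'})$. Each model assigns a norm to
  $v$. We show that among models in $\M^{\le c}$ this norm attains its
  maximum and its minimum. Choose a smooth surjection
  $X\to\M^{\le c}$, with $X$ affine of finite type over $\V$ and $\cL$
  trivial on $X$. Every $\V'$-point lifts to $X$. The scheme of
  isomorphisms with $\xi_{K'}$ is finite over $X_{K'}$, and $v$ is an
  invertible function on it. Its points above $X(\V')$ form an
  affinoid, so the maximum modulus principle applies to $v$ and $1/v$.

  Take a model that is extremal in the direction given by
  (\ref{eq:height}). If it were not stable, $\xi_a$ would be a model in
  $\M^{\le c}$ beyond the extremum.
\end{demo}

\begin{lemma}\label{lem:smooth}
  $\M^{st}$ is a smooth separated Deligne--Mumford stack over $\V$.
\end{lemma}
\begin{demo}
  Some group isogenous to $G$, by an isogeny of degree prime to $p$,
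  has a representation whose trace form is nondegenerate modulo $p$
  \cite[I.5.3]{ss}. One takes the standard representation for the
  classical types and the adjoint one for the others. Deformations of
  $\xi$ are governed by the complex
  $D:\ad_\fb\E\to\ad_\fn\E\otimes\Omega^1(S)$, where the subscript
  prescribes the values on $S$. By the trace form this complex is its
  own Serre dual. So the obstruction space $H^2$ is dual to
  $H^0=\Lie\mathrm{Aut}(\xi)$. As $\mathrm{Aut}(\xi)$ is finite, it
  remains to show that it is smooth.

  This is clear in characteristic $0$. In characteristic $p$ we use a
  device of \cite{br}. The orthogonal projection of $g-1$ to $\fg$
  defines an isomorphism from the formal completion of $G$ at $1$ to
  that of $\fg$ at $0$. It commutes with conjugation. Considering
  conjugation by $\rho$, we see that it identifies the completions of
  $B$ and $\fb$. It therefore identifies the infinitesimal
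  automorphisms of $\E$ fixing $\theta$ and the $b_s$ with the
  infinitesimal sections of $\ad_\fb\E$ commuting with $\theta$. So the
  completion of $\mathrm{Aut}(\xi)$ is that of the vector space $H^0$,
  and is smooth.
\end{demo}

\section{Degeneration to Higgs Fields}

\begin{thm}\label{thm:good}
  Suppose that $G$ is almost simple and not of type $A$, and that $p$
  is good for $G$. If $E$ is irreducible, rigid and satisfies
  {\rm\bf H1} and {\rm\bf H2}, then $R(E)\ge\omega$.
\end{thm}
\begin{demo}
  \emph{Step 1: a normal form.} Let $f$ be the sum of the negative
  simple root vectors. Over $\bZ_{(p)}$, the module $[f,\fn]$ has a
  complement in $\fb$ with a basis of elements $y_i$, homogeneous of
  height $m_i$. In characteristic $p$ the element $f+\sum c_iy_i$ is
  nilpotent only if all $c_i$ vanish. This is the Kostant slice
  \cite[\S3]{riche}.

  By Arinkin's theorem \cite[\S1.2]{arinkin}, an irreducible
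  connection over $\bar K(x)$ has a gauge in which its form is the sum
  of an element of $\fb$ and of nonzero multiples of all the negative
  simple root vectors. For the adjoint group, further gauge
  transformations in $B$ bring it to the Drinfeld--Sokolov form
  \[
    d+\Big(f+\sum v_iy_i\Big)dx,\qquad v_i\in K(x).
  \]
  Suppose all $|v_i|\le1$. The $G$-connection defined by this formula
  has radius at least $\omega$, and differs from $E$ by a torsor under
  the center of $G$. On an irreducible representation this is a twist
  by $d+dh/mh$, where $h\in K(x)^\times$ and $m$ is the order of the
  center. As $p\nmid m$, we get $R(E)\ge\omega$.

  We now assume that some $|v_i|>1$ and derive a contradiction. We may
  replace $G$ by its adjoint group. Choose $\hbar$ with
  $\max|\hbar^{m_i+1}v_i|=1$, so that $0<|\hbar|<1$. After conjugation
  by $\rho(\hbar)$ we have
  \begin{equation}\label{eq:oper}
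    \hbar\nabla=\hbar d+\Big(f+\sum\hbar^{m_i+1}v_iy_i\Big)dx .
  \end{equation}
  This is integral and its reduction is not nilpotent. By
  (\ref{eq:nilp}), $|\hbar\partial|_{sp}=1$ on $E(\fg)$.

  \emph{Step 2: local lattices.} Conjugate $g_s$ into $B$, with
  semisimple part $\exp(-2\pi i\lambda_s)\in T$. By \textbf{H2} we can
  take $\lambda_s\in X_*(T)\otimes\bZ_{(p)}$, and after translation by
  $X_*(T)$ we can take it strictly antidominant. Form the stack $\M$
  of section \ref{sec:stable} with these $\lambda_s$ and $\hbar$.

  Let $H_s$ be the connected centralizer of the semisimple part, and
  put $B_s=B\cap H_s$ and $\fn_s=\fn\cap\Lie H_s$. Write the unipotent
  part of $g_s$ as $\exp(-2\pi ie_s)$, with $e_s\in\fn_s$. Over any
  $K$-algebra, a formal logarithmic connection with residue conjugate
  to $\lambda_s$ is \'etale locally isomorphic to
  \[
    d+\big(\lambda_s+\Ad(t^{-\lambda_s})e\big)\frac{dt}{t},
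    \qquad e\in\fn_s .
  \]
  Indeed the coefficient of $t^m$ can be removed except on the kernel
  of $\ad\lambda_s+m$. The gauge transformation $t^{\lambda_s}$ turns
  this form into $d+e\,dt/t$. It follows that the isomorphisms between
  two such forms are the $t^{-\lambda_s}bt^{\lambda_s}$, with
  $b\in B_s$ conjugating one $e$ to the other. It also follows that
  the monodromy is $\exp(-2\pi i\lambda_s)\exp(-2\pi ie)$.

  Put $H=\prod H_s$, and let
  $\tilde{\mathcal N}=\prod H_s\times^{B_s}\fn_s$ be the Springer
  resolution of its nilpotent cone. Restriction to the formal disks
  gives a morphism
  \[
    r:\M_K\to\prod_s[\fn_s/B_s]=[\tilde{\mathcal N}/H].
  \]
  Let $Z\subset\tilde{\mathcal N}$ be the reduced fiber over $(e_s)$.
  It is projective, of pure dimension $d$ say. Modifying the lattices
  of $E$ by $t^{-\lambda_s}h_st^{\lambda_s}$, for $(h_sB_s)\in Z$,
  gives a morphism $Z\to\M_K$. Its composite with $r$ is the natural
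  map.

  Let $W$ be the closure of $H\cdot Z$. It has pure codimension $d$ in
  $\tilde{\mathcal N}$. The inverse image $X$ of a Slodowy slice at
  $(e_s)$ is smooth of dimension $2d$, and meets $W$ transversally in
  $Z$ \cite[ch.~3]{cg}. The intersection form of $X$ on the components
  of $Z$ is nondegenerate. Indeed the direct image of $\bQ_X[2d]$ on
  the slice is perverse by semismallness, and semisimple by the
  decomposition theorem \cite{bbd}. The form is the map from its
  costalk to its stalk at $(e_s)$ in degree $0$, and only punctual
  summands contribute to either. So $Z$ has a component $Z_0$ with
  $Z_0\cdot W\ne0$.

  For a projective scheme $Z'$ of pure dimension $d$ mapping to a
  stack, and a perfect complex $\cF$ on the stack, let $I(Z',\cF)$ be
  the degree on $[Z']$ of $\mathrm{ch}_d$ of the derived pullback of
  $\cF$. We have shown that
  \begin{equation}\label{eq:nonzero}
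    I(Z_0,Lr^*\O_W)=Z_0\cdot W\ne0 .
  \end{equation}

  \emph{Step 3: a proper substack.} Points of $r^{-1}[W/H]$ have local
  monodromy in the $\overline{C_s}$. Let $Y$ be the set of those whose
  restriction to $U$ is isomorphic to $E$. By rigidity, the orbit of
  $E$ is open and closed in (\ref{eq:betti}). Since monodromy varies
  continuously in complex families, $Y$ is open and closed in
  $r^{-1}[W/H]$. It contains the image of $Z_0$, and it lies in
  $\M^{st}$ because $E$ is irreducible.

  The closure $\Y$ of $Y$ in $\M^{st}$ is proper over $\V$. As it is
  separated and of finite type, it suffices to extend any point of $Y$
  over the fraction field of a discrete valuation ring over $\V$,
  after an extension of valued fields \cite[Tag 0CQM]{stacks}. The
  gauge (\ref{eq:oper}) extends the torsor and the $\hbar$-connection
  over the generic point of the special fiber of $\P^1$. A torsor
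  under a reductive group extends across closed points of a regular
  surface \cite[thm.~6.13]{cts}. Then $D$ extends by normality, and
  the $b_s$ extend because $G/B$ is proper. Lemma \ref{lem:langton}
  now gives a stable model.

  Each cohomology sheaf of $Lr^*\O_W$ is the direct sum of a part
  supported on $Y$ and a part supported away from $Y$. The first
  extends to a coherent sheaf on $\M^{st}$ supported on $\Y$. By lemma
  \ref{lem:smooth}, coherent sheaves on $\M^{st}$ are perfect
  complexes. So (\ref{eq:nonzero}) gives a coherent sheaf $\cF$ on
  $\M^{st}$, supported on $\Y$, with $I(Z_0,\cF)\ne0$.

  The stack $\Y$ has a finite cover by a scheme
  \cite[thm.~16.6]{lmb}. Pull this cover back to $Z_0$, take the
  closure of the graph of a dominating component in a projective
  model, and apply Chow's lemma. We obtain a flat projective
  $\V$-scheme $\cZ$ with a map to $\Y$, whose generic fiber is integral
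  and generically finite onto $Z_0$. Degrees of Chern classes are
  constant in flat projective families
  \cite[\S\S10.2, 20.3]{fulton}. Therefore
  \begin{equation}\label{eq:special}
    I(\cZ_k,\cF)=I(\cZ_K,\cF)\ne0 .
  \end{equation}

  \emph{Step 4: scaling the Higgs field.} The coefficients of the
  characteristic polynomial of $\ad\theta$ define a morphism
  \[
    h:\M_k\to\bigoplus_{m>0}H^0(\P^1_k,\Omega^1(S)^{\otimes m}),
  \]
  which is $\Gm$-equivariant with positive weights on the target. As
  $\Y_k$ is proper, $h(\Y_k)$ is finite. It does not contain $0$. For
  each point of $\Y_k$ is the reduction of a model of
  $(E,\hbar\nabla)$ over some valued extension of $K$, and by
  (\ref{eq:nilp}) and step 1 its $\ad\theta$ is not nilpotent. Hence
  $t\cdot\Y_k$ is disjoint from $\Y_k$ for all but finitely many
  $t\in\bar k^\times$.

  The translates of $\cZ_k\to\M^{st}_k$ form a family over $\Gm$, in
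  which the number (\ref{eq:special}) is constant. For general $t$ the
  translate misses the support of $\cF$, so the number is zero. This
  is the desired contradiction.
\end{demo}

Only one case allowed by \textbf{H3} remains.

\begin{prop}\label{prop:g2}
  The conclusion of theorem \ref{thm:good} also holds for $G=G_2$ and
  $p=3$.
\end{prop}
\begin{demo}
  Let $V$ be the representation of dimension $7$, and discard the
  points with $g_s=1$. By \textbf{H2}, no semisimple part has
  centralizer $\SL_3$. The remaining classes have dimension $6$, $8$,
  $10$ or $12$, and act on $V$ as follows (cf.\ \cite{dr}).
  \begin{itemize}
  \item In dimension $6$, $g_s$ is unipotent with blocks
    $(2,2,1,1,1)$.
  \item In dimension $8$, it is unipotent with blocks $(3,2,2)$, or an
    involution with four eigenvalues $-1$.
  \item In dimension $10$, it is unipotent with blocks $(3,3,1)$, or
    an involution times a commuting root element, or semisimple with
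    centralizer $\GL_2$. In each case its minimal polynomial has degree
    at most $5$.
  \end{itemize}
  Since $\sum\dim C_s=28$, we have $|S|=3$ or $4$.

  If $|S|=4$, the ranks of the $g_s-1$ add up to at most
  $\sum(\dim C_s-4)=12$. Then $\chi(\P^1,j_*E(V))>0$, so $V$ has an
  invariant vector. It is not isotropic, since the stabilizer of an
  isotropic line is parabolic. So $E$ comes from an irreducible rigid
  $\SL_3$-connection, and proposition \ref{prop:linear} applies.

  Suppose $|S|=3$. Choose a cyclic vector $v$ of $E(V)$, killed by
  $\partial^7+\sum c_i\partial^{7-i}$. If all $|c_i|\le1$ we are done.
  Otherwise choose $\hbar$ with $\max|\hbar^ic_i|=1$. The
  $(\hbar\partial)^iv$ span a lattice for the Gauss norm on which
  $\hbar\partial$ has a reduction that is not nilpotent. Together with
  a Deligne extension of $E(V)$, this lattice defines a vector bundle
  on $\P^1_\V$ with a logarithmic $\hbar$-connection. Let $\theta$ be
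  the resulting Higgs field on $\P^1_k$, with residues $\theta_s$.

  The exponents are integral, so the $\theta_s$ are nilpotent. Ranks
  can only drop under reduction. In dimensions $6$, $8$ and $10$
  respectively, we therefore have $\mathrm{rk}\,\theta_s\le2$,
  $\mathrm{rk}\,\theta_s^2\le1$ and $\theta_s^5=0$.

  By the Brauer--Nesbitt argument, the characteristic polynomial of
  the reduction of $\hbar\partial$ on any module does not depend on
  the lattice. As $V$ is self-dual, that of $\theta$ has the form
  $y^7+a_2y^5+a_4y^3+a_6y$, where $a_m$ is a section of
  $\Omega^1(S)^{\otimes m}\simeq\O(m)$. Since $a_2$ vanishes on $S$, it
  is zero. We claim that $a_6$ vanishes at $s$ to order at least
  $7-\frac12\dim C_s$. This is clear in dimension $12$. In dimension
  $10$ the eigenvalues of $\theta$ have order at least $1/5$. In
  dimension $8$, $a_6^2$ is a sum of $6\times6$ minors of $\theta^2$,
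  and has order at least $5$. In dimension $6$, the $6\times6$ minors
  of $\theta$ have order at least $4$. So $a_6$ has at least $21-14=7$
  zeros, and vanishes.

  The eigenvalues of $\theta$ are thus $0,0,0,\pm y,\pm\sqrt{-1}\,y$
  with $y\ne0$. The eigenvalue $0$ then has multiplicity $7$ on
  $\Lambda^3V$, and multiplicity $11$ on $\Sym^2V\oplus V$. This is
  impossible, since these representations of $G_2$ are isomorphic over
  $K$.
\end{demo}

\section{Frobenius Structure}

We need to pull back by Frobenius before knowing overconvergence. For
a point $s$ put $t_s=x-s$ if $|s|\le1$, and $t_s=1/x-1/s$ otherwise.
Call $s$ \emph{Teichm\"uller} if it is $0$, $\infty$, or a root of
unity of order prime to $p$. Let $S$ and $S'$ satisfy \textbf{H1}, and
let $s'\mapsto s$ be a bijection between them. We consider regular
singular modules $M$ on $\P^1\setminus S$ in two situations.
\begin{description}
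\item[(a)] All points are Teichm\"uller, $s=s'^p$, and $R(M)>|p|$. We
  put $m=p$.
\item[(b)] Each $s'$ has the same reduction as $s$, and $R(M)=1$. We
  put $m=1$.
\end{description}
In both cases let $\phi(x)=x^m$.

\begin{lemma}\label{lem:transport}
  There is an exact, fully faithful tensor functor $M\mapsto M'$ to
  regular singular modules on $\P^1\setminus S'$, with
  $M'\simeq\phi^*M$ outside closed subdisks of the residue disks of
  $S'$. It raises local monodromy to the power $m$, and
  $R(M')=R(M)^{1/m}$. It preserves the class of irreducible rigid
  $G$-connections satisfying {\rm\bf H2}.
\end{lemma}
\begin{demo}
  Define a map $\psi_s$ between the residue disks of $s'$ and $s$ by
  $t_s\circ\psi_s=t_{s'}^m$. Then
  $|t_s\circ\phi-t_s\circ\psi_s|\le\delta$ for some $\delta<R(M)$; in
  case (a) we can take $\delta=|p|$. The generic radius on the circle
  $|t_s|=\eta$ is continuous in $\eta$ \cite[thm.~11.3.2]{ked}. So the
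  Taylor series of $M$ gives a horizontal isomorphism
  $\phi^*M\simeq\psi_s^*M$ on an annulus $\eta_0<|t_{s'}|<1$,
  compatible with tensor products. Use it to glue $\phi^*M$, outside
  the disks $|t_{s'}|\le\eta_0$, to the $\psi_s^*M$. The result is a
  meromorphic connection on the analytic projective line, which is
  algebraic by GAGA. This defines $M'$, and its local monodromy is as
  stated. In case (a) we have $R(M)>\omega^p$, and the formula for the
  radius is the theorem of Christol and Dwork on Frobenius antecedents
  \cite[10.3.2, 10.4.2]{ked}.

  For full faithfulness it suffices to show that every horizontal
  section $v'$ of $M'$ comes from $M$. In case (b) this is clear. In
  case (a) write $v'=\sum_{0\le i<p}x^i\phi^*v_i$ over $F$. Then
  $\nabla v_i=-(i/p)v_i\,dx/x$. For $i\ne0$ a nonzero $v_i$ would span
  a submodule of radius $\omega^p<R(M)$. So $v'$ is invariant under
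  $\mu_p$, and descends along $\phi$ outside the small disks. The same
  argument, on a circle near the boundary of each residue disk, shows
  that $v'$ descends along $\psi_s$. The Taylor isomorphism carries
  $\phi^*v$ to $\psi_s^*v$ when $v$ is horizontal, so the descended
  sections glue.

  Now let $E$ be irreducible and rigid and satisfy \textbf{H2}. A
  parabolic reduction of $E'$ would give a submodule of rank one of
  some $E'(V)$, lying in the cone of highest weight vectors. Its
  exponents are rational, so some tensor power of it is spanned by a
  horizontal section. This section comes from $E$ and gives a
  parabolic reduction of $E$, which is impossible. Finally $g_s^m$ and
  $g_s$ have the same centralizer, so $E'$ is rigid by
  (\ref{eq:rigid}).
\end{demo}

If $R(E)=1$, we write $E^\dagger$ for the tensor functor
$V\mapsto E(V)^\dagger$. Suppose that $S$ reduces into $\P^1(\bF_q)$,
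and let $\phi_q$ be the $K$-linear map $x\mapsto x^q$. A
\emph{$q^{th}$-power Frobenius structure} on $E^\dagger$ is an
isomorphism of tensor functors $\phi_q^*E^\dagger\simeq E^\dagger$.
After replacing $q$ by a power we have $k\subset\bF_q$, and then each
$E(V)^\dagger$ is an overconvergent $F$-isocrystal in the usual sense.

\begin{thm}\label{thm:main}
  Let $G$ be a connected reductive group, and let $E$ be an
  irreducible rigid $G$-connection satisfying {\rm\bf H1--H3}. Then
  $E(V)$ is overconvergent for every representation $V$.

  Let $q$ be a power of $p$ such that $q\equiv1\pmod N$ and $S$ reduces
  into $\P^1(\bF_q)$. Let $\nu$ be the (finite) number of irreducible
  $G$-local systems on $U$ with local classes $C_s$. Then, over a
  finite extension of $K$, $E^\dagger$ has a $(q^l)^{th}$-power
  Frobenius structure for some $l$ with $1\le l\le\nu$.
\end{thm}

The number $\nu$ is topological, and so does not depend on $p$. For
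$\GL_n$ it is $1$, by \cite{katz}.

\medskip
\begin{demo}
  Let $\Sigma(S)$ be the set of classes of irreducible rigid
  $G$-connections on $\P^1\setminus S$ with all $g_s^N$ unipotent. It
  is finite, and by the Riemann--Hilbert correspondence its cardinality
  depends on $S$ only through $|S|$.

  Decompose a member of $\Sigma(S)$ as in lemma \ref{lem:lift}.
  Proposition \ref{prop:linear} applies to the torus and to the factors
  of type $A$. If $p=2$, the other factors have type $C$ by
  \textbf{H3}, and it applies to them as well. If $p$ is odd, theorem
  \ref{thm:good} or proposition \ref{prop:g2} applies to each of the
  other factors. So the radius is $1$ if $p=2$, and at least $\omega$
  if $p$ is odd. In both cases it exceeds $|p|$.

  Suppose first that $S$ is Teichm\"uller, and write $q=p^f$. Applying
  case (a) of lemma \ref{lem:transport} $f$ times gives an injection
  $\Phi:\Sigma(S)\to\Sigma(S)$ with $R(\Phi E)=R(E)^{1/q}$. Since
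  $q\equiv1\pmod N$, the element $g_s^q$ is conjugate to $g_s$. Hence
  $\Phi$ permutes the $\nu$ connections with local classes $C_s$, and
  $\Phi^lE\simeq E$ for some $l\le\nu$. This gives
  $R(E)=R(E)^{1/q^l}$, so $R(E)=1$. It also gives
  $E^\dagger\simeq(\Phi^lE)^\dagger\simeq\phi_{q^l}^*E^\dagger$.

  In general let $S_0$ be the Teichm\"uller set with the same reduction
  as $S$. Case (b) of lemma \ref{lem:transport} now gives an injection
  $\Sigma(S_0)\to\Sigma(S)$ that preserves the local classes and the
  associated isocrystals. As the two sets have the same cardinality,
  it is a bijection, and the theorem follows.
\end{demo}

\section{Torsion Primes}

\begin{thm}\label{thm:sharp}
  Let $G$ be almost simple of type $A$, $C$, $B_3$, $D_4$ or $G_2$, and
  let $p$ be a torsion prime of $G$. There is an irreducible rigid
  $G$-connection with three singular points satisfying {\rm\bf H1},
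  with unipotent local monodromy, that is not overconvergent.
\end{thm}
\begin{demo}
  We use Christol's transfer theorem (\cite{christol},
  \cite[thm.~13.7.1]{ked}) in the following form. Suppose that
  $R(M)=1$, that $s$ is the only singularity in its residue disk, and
  that the local monodromy at $s$ is unipotent. Then on this disk $M$
  is isomorphic, meromorphically at $s$, to $d+e\,dt_s/t_s$ with $e$
  constant and nilpotent.

  \emph{Types $A$ and $C$.} Let $G=\SL_n/\mu_m$ with $p\mid m\mid n$.
  Let $M$ be the hypergeometric module of the operator
  $(x\partial)^n-x(x\partial+1/p)^n$. It is irreducible and rigid
  \cite{bh}. Its monodromy is unipotent at $0$ and $1$, and is a
  $p^{th}$ root of unity times a unipotent at $\infty$. So it defines a
  $G$-connection $E$ with unipotent local monodromy. For $p=2$ the
  module $M$ is symplectic, and we get in the same way a connection for
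  the adjoint symplectic group.

  In both cases $\Sym^nM$ is one of the $E(V)$. If $E$ were
  overconvergent, the $n^{th}$ power of the solution
  \[
    y=\sum_{i\ge0}\Big(\frac{(1/p)_i}{i!}\Big)^nx^i
  \]
  would converge for $|x|<1$. The coefficient of $x^i$ has valuation
  $n(\sigma(i)-pi)/(p-1)$, where $\sigma(i)$ is the sum of the digits
  of $i$ in base $p$. Put $x=cz$ with $v(c)=np/(p-1)$. Then
  $y=1+bu(z)$, where $v(b)=n/(p-1)$ and the series $u$ has integral
  coefficients, infinitely many of them units. Since $v(b)>1/(p-1)$,
  the series $(y^n-1)/nb$ is congruent to $u$ modulo the maximal ideal.
  So $y^n$ has radius of convergence $|c|<1$ in $x$.

  \emph{Types $G_2$, $B_3$ and $D_4$.} Here $p=2$. Dettweiler and
  Reiter \cite[thm.~1]{dr} construct a module $M_0$ of rank $7$ on
  $\P^1\setminus\{0,1,\infty\}$ with monodromy dense in $G_2$. With the
  points suitably ordered, its local monodromy is regular unipotent at
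  $x=0$, unipotent with blocks $(3,2,2)$ at $x=1$, and an involution at
  $\infty$. Let $M$ be its pullback by $x=u^2$, which is singular at
  $u=0,\pm1$. The local classes have dimensions $12,8,8$, so $M$ comes
  from an irreducible rigid $G_2$-connection. Moreover
  $\chi(\P^1,j_*M)=14-6-4-4=0$, so $H^1(\P^1,j_*M)=0$. Since
  $\mathfrak{so}_7$ and $\mathfrak{so}_8$ are sums of $\fg_2$ and
  copies of the representation of dimension $7$, the induced
  connections of types $B_3$ and $D_4$ are irreducible and rigid too.

  In the coordinate $w=2/(u-1)$ the singular points are $-2,-1,\infty$,
  so \textbf{H1} holds. The residue disk $\Delta=\{|w|<1\}$ contains
  both $u=0$ and $u=\infty$, and is stable under $\iota:u\mapsto-u$.
  Put
  \[
    z=\frac{x}{1-x}=-\frac{(w+2)^2}{4(w+1)} .
  \]
  Suppose $M$ is overconvergent. By the transfer theorem it has a basis
  of horizontal sections over $\O(\Delta)[1/z][\log z]$, where $\log z$
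  is a formal symbol fixed by $\iota$. Expand these sections at $u=0$.
  As $M_0$ is unipotent at $x=0$, they are all fixed by $\iota$. Now
  expand them at $u=\infty$, replacing $\log z$ by $-\log(1-1/x)$. We
  obtain a basis of horizontal sections of $M_0$ over $K((1/x))$. This
  contradicts the fact that $M_0$ has nontrivial monodromy at $\infty$.
\end{demo}

\end{document}
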